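\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\wh}{\widehat}
\newcommand{\sm}{\smallsetminus}
\newcommand{\gen}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Surface subgroups of cubulated hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $\Gamma$ be a one-ended word-hyperbolic group that acts properly and cocompactly on a CAT(0) cube complex. We prove that $\Gamma$ has a quasiconvex surface subgroup. This applies to graphs of free groups with quasiconvex edge groups of any rank, to $C'(1/6)$ groups and to hyperbolic free-by-cyclic groups. On the way, we show that $\Gamma$ has a one-ended quasiconvex subgroup that is both locally quasiconvex and free-by-cyclic.
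\end{abstract}

Call a subgroup a \emph{surface subgroup} if it is isomorphic to the fundamental group of a closed aspherical surface. A surface subgroup is the simplest obstruction to being virtually free. Gromov asked whether, among hyperbolic groups, this obstruction is always present \cite{BestvinaQ}.

\begin{question}\label{q: Gromov}
Must a one-ended hyperbolic group contain a surface subgroup?
\end{question}

The answer is affirmative for closed hyperbolic 3-manifold groups \cite{KM}, for random groups \cite{CWalker} and for random graphs of free groups \cite{CWilton}. The work closest to this paper concerns graphs of free groups with cyclic edge groups. Calegari found surface subgroups in these when the second rational homology is non-zero \cite{Calegari}. Wilton proved that a one-ended hyperbolic group of this kind either is a surface group or has a finitely generated one-ended subgroup of infinite index \cite{W12}.

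Wilton later improved that theorem in two different directions. In \cite{W18} he found a surface subgroup, under the same hypothesis. In \cite{W24} he found a one-ended subgroup of infinite index, assuming only that the hyperbolic group is \emph{cubulated}, that is, that it acts properly and cocompactly on a CAT(0) cube complex. Our main theorem obtains the stronger conclusion from the weaker hypothesis.

\begin{theorem}\label{t: Main}
Let $\Gamma$ be a cubulated hyperbolic group. If $\Gamma$ is one-ended, or more generally is not virtually free, then $\Gamma$ has a quasiconvex surface subgroup.
\end{theorem}

A hyperbolic group with a quasiconvex hierarchy is virtually cubulated \cite{Wise21}. So the cyclic edge groups of \cite{W12,W18} can be replaced by quasiconvex edge groups of any rank.

\begin{corollary}
Let $\Gamma$ be a one-ended hyperbolic group that splits as a finite graph of free groups. If the edge groups are quasiconvex in $\Gamma$, then $\Gamma$ has a quasiconvex surface subgroup.
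\end{corollary}

Further examples come from the cubulation theorems of Wise \cite{Wise04,Wise21} and Hagen--Wise \cite{HagenWise}.

\begin{corollary}
Finitely presented $C'(1/6)$ groups, one-relator groups with torsion and hyperbolic groups of the form $F_n\rtimes\Z$ are either virtually free or have a quasiconvex surface subgroup.
\end{corollary}

A recent preprint asserts that all hyperbolic one-relator groups are virtually compact special \cite{OpenAI}. Given that result, they can be added to the list. For special groups, hyperbolicity need not be assumed.

\begin{corollary}
A virtually compact special group is either virtually free or has a surface subgroup.
\end{corollary}
\begin{proof}
Such a group is hyperbolic or contains $\Z^2$; see \cite{CH} and the proof of \cite[Corollary B]{W24}.
\end{proof}

Theorem \ref{t: Main} does not settle Question \ref{q: Gromov} in general. For instance, it does not apply to infinite groups with Kazhdan's property (T). It does show that Question \ref{q: Gromov} is equivalent to asking for any one-ended cubulated hyperbolic subgroup.

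The proof has two parts. We call a group \emph{free-by-cyclic} if it maps onto $\Z$ with free kernel, possibly of infinite rank. A hyperbolic group is \emph{locally quasiconvex} if all its finitely generated subgroups are quasiconvex.

\begin{theorem}\label{t: Free-by-cyclic}
A cubulated hyperbolic group that is not virtually free has a quasiconvex subgroup that is one-ended, locally quasiconvex and free-by-cyclic.
\end{theorem}

Known results then reduce us to the case in which the boundary is the Menger curve. There we construct a subgroup to which \cite{W18} applies.

\begin{theorem}\label{t: Menger}
Let $G$ be a cubulated hyperbolic group that is locally quasiconvex and free-by-cyclic, and suppose that $\partial G$ is the Menger curve. Then $G$ has a one-ended subgroup that splits as a finite graph of finitely generated free groups with infinite cyclic edge groups.
\end{theorem}

Here is the idea of Theorem \ref{t: Menger}. A thick slab of the infinite cyclic cover has free fundamental group. There is enough room in the Menger curve to draw embedded loops that fill the top and bottom of the slab, and these make the slab group relatively freely indecomposable. Each loop must now be glued to a matching loop. We expose a matching loop in the interior of the slab by deleting a sparse family of walls. The number of loops on the top and bottom does not depend on the thickness, so a thick enough slab has room for all the matching loops.

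Several of our tools are borrowed. Sparse deletion in a finite cover is the strategy of \cite{W12,W24}. Theorem \ref{t: Free-by-cyclic} depends on theorems of Jaikin-Zapirain \cite{JZ} and Kielak--Linton \cite{KL}, and the inequality in Lemma \ref{l: L2} follows an argument of Antol\'in--Jaikin-Zapirain \cite{AJ}. Lemma \ref{l: Avoidance} is a simple form of the obstacle avoidance of Mackay--Sisto \cite{MS}. The final gluing is a Klein--Maskit combination.

\section{Quasiconvex subgroups}

We write $\Lambda Y\subseteq\partial G$ for the limit set of a subset $Y$ of a hyperbolic group $G$. The following facts about a quasiconvex subgroup $K$ of a torsion-free hyperbolic group $G$ are standard. Only finitely many double cosets $KgK$ satisfy $K\cap gKg^{-1}\neq 1$, and if $K$ is malnormal then distinct cosets of $K$ have disjoint limit sets \cite{GMRS}. The action of $K$ on $\partial G\sm\Lambda K$ is free, properly discontinuous and cocompact \cite{Swenson}. Also, if the edge groups of a splitting of $G$ are quasiconvex then so are the vertex groups \cite{Bowditch}.

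\begin{theorem}[Agol \cite{Agol}, Haglund--Wise \cite{HW}, Haglund \cite{Haglund}]
A cubulated hyperbolic group is virtually the fundamental group of a compact special cube complex. Its quasiconvex subgroups are cubulated and separable.
\end{theorem}

We need three results of Wilton. The third rests on strong accessibility \cite{LT}.

\begin{theorem}[Wilton]\label{t: Wilton}
Let $\Pi$ be the fundamental group of a finite graph of finitely generated non-abelian free groups with infinite cyclic edge groups.
\begin{enumerate}
\item If no vertex group splits freely relative to its incident edge groups, then $\Pi$ is one-ended \cite[Theorem 18]{W12}.
\item If $\Pi$ is one-ended and hyperbolic, then it has a surface subgroup \cite[Theorem A]{W18}.
\item Every torsion-free one-ended hyperbolic group has either a quasiconvex surface subgroup, or a one-ended quasiconvex subgroup that does not split over a cyclic group \cite[Corollary B]{W18}.
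\end{enumerate}
\end{theorem}

\begin{lemma}\label{l: Null}
Let $J\subseteq K$ be quasiconvex subgroups of $G$, and let $Y\subseteq\partial G$ be a compact $J$-invariant set with $Y\cap\Lambda K=\Lambda J$. For each $\epsilon>0$, only finitely many cosets $kJ\in K/J$ satisfy $\diam(kY)>\epsilon$.
\end{lemma}
\begin{proof}
Take each $k$ to be shortest in its coset. Then $1$ is a point of $J$ nearest to $k^{-1}$. So the elements $k^{-1}$ accumulate only in $\Lambda K\sm\Lambda J$, which misses $Y$. The convergence property of the action on $\partial G$ gives $\diam(kY)\to 0$.
\end{proof}

\section{A free-by-cyclic subgroup}

In this section we prove Theorem \ref{t: Free-by-cyclic}. Call a splitting of a hyperbolic group \emph{simple} if it has one edge, the vertex groups are finitely generated and free, and the edge group is malnormal and quasiconvex.

\begin{remark}\label{r: Minimal}
Suppose that a non-free hyperbolic group is a finite graph of finitely generated free groups, and that each edge group is malnormal and quasiconvex. Take a minimal connected subgraph whose fundamental group is not free. This group is quasiconvex, and any edge of the subgraph defines a simple splitting of it.
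\end{remark}

\begin{lemma}\label{l: Simple}
A cubulated hyperbolic group that is not virtually free has a non-free quasiconvex subgroup with a simple splitting.
\end{lemma}
\begin{proof}
Pass to the fundamental group of a compact special cube complex. Cutting repeatedly along hyperplanes gives a quasiconvex hierarchy that ends in trivial groups. Some group $\Gamma$ in this hierarchy is not free, but splits over a quasiconvex subgroup $H$ with free vertex groups. By separability, there is a normal subgroup $\Gamma'$ of finite index such that $\Gamma'H$ misses the finitely many double cosets $HgH\neq H$ with $H\cap gHg^{-1}\neq 1$. Every edge group of the induced splitting of $\Gamma'$ is malnormal in $\Gamma'$. Since $\Gamma$ is torsion-free, $\Gamma'$ is not free, and Remark \ref{r: Minimal} applies.
\end{proof}

Next we make all subgroups of small rank free, while keeping the rank of the edge groups fixed. We use the Malnormal Special Quotient Theorem together with the structure of Dehn filling kernels.

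\begin{theorem}[Wise \cite{Wise21}, Osin \cite{Osin}, Groves--Manning--Sisto \cite{GMS}, Sun \cite{Sun}]\label{t: Filling}
Let $H$ be a malnormal quasiconvex subgroup of a cubulated hyperbolic group $\Gamma$. There is a normal subgroup $\wh H$ of finite index in $H$ whose normal closure $L$ in $\Gamma$ has the following properties.
\begin{enumerate}
\item The quotient $\Gamma/L$ is residually finite, and $L\cap H=\wh H$.
\item The group $L$ is the free product of the conjugates $g\wh Hg^{-1}$, where $g$ runs over a suitable left transversal for $HL$ in $\Gamma$.
\end{enumerate}
\end{theorem}

A finite family of subgroups is a \emph{free factor system} if suitable conjugates of its members are distinct factors in a free product decomposition.

\begin{lemma}\label{l: r-free}
Let $\Gamma$ be a non-free cubulated hyperbolic group with a simple splitting. There is an integer $M$ with the following property. For every $r$, there is a subgroup $\Gamma_r$ of finite index whose induced splitting has edge groups of rank $M$, and in which every subgroup of rank at most $r$ is free.
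\end{lemma}
\begin{proof}
Let $H$ be the edge group, take $\wh H$ and $L$ from Theorem \ref{t: Filling}, and let $M$ be the rank of $\wh H$. For an edge $e$ of the Bass--Serre tree, write $L_e$ for its stabiliser in $L$. The groups $L_e$ are distinct, by malnormality, and they are exactly the conjugates of the free factors in Theorem \ref{t: Filling}. The Kurosh theorem therefore gives the following.
\begin{quote}
$(\dagger)$ If a subgroup $B\subseteq L$ contains $L_{e_1},\ldots,L_{e_k}$, and the $e_i$ lie in distinct $B$-orbits, then the $L_{e_i}$ form a free factor system of $B$.
\end{quote}

Realise a vertex group $A$ as the fundamental group of a finite graph, and let $Y$ be the regular cover corresponding to $L\cap A$. For each edge $e$ at the vertex fixed by $A$, the group $L_e$ is carried by a finite connected subgraph of $Y$. These subgraphs may be chosen from finitely many orbits under the deck group, so their diameters are bounded by some $D$.

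Since $\Gamma/L$ is residually finite, we can choose a normal subgroup $\Gamma_r\supseteq L$ of finite index with two properties. First, $\Gamma_r\cap H=\wh H$. Second, for each vertex group $A$, the covering map from $Y$ to the finite graph $Y_r$ that corresponds to $\Gamma_r\cap A$ is injective on balls of radius $6rD+1$. The edge groups of $\Gamma_r$ have rank $M$.

Consider at most $6r$ of the edge groups incident at a vertex of the graph of groups for $\Gamma_r$. They are carried by subgraphs of $Y_r$, and each component of the union of these subgraphs lifts homeomorphically to $Y$. By $(\dagger)$, the edge groups in one component form a free factor system of its fundamental group. The components are disjoint, so all the edge groups together form a free factor system of $\pi_1Y_r$. Hence every connected subgraph of groups with at most $3r$ edges has free fundamental group.

Suppose that $\Gamma_r$ has a non-free subgroup of rank at most $r$. By Grushko's theorem it has one, $P$ say, that is freely indecomposable. Distinct edges of the Bass--Serre tree have trivial common stabiliser. So, by Weidmann's acylindrical accessibility theorem \cite{Weidmann}, the quotient by $P$ of its minimal subtree has at most $2r-1$ vertices. This quotient has first Betti number at most $r$, so it has at most $3r$ edges. Thus $P$ is conjugate into one of the free groups just described, which is a contradiction.
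\end{proof}

For a countable group $P$, let $\U(P)$ be the algebra of affiliated operators. Recall that $b^{(2)}_i(P')=\dim_{\U(P)}H_i(P';\U(P))$ for any subgroup $P'\subseteq P$ \cite{Luck}. We write $I_P$ for the augmentation ideal of $\Q P$. For a free group $A$, let $\mathcal{D}(A)\subseteq\U(A)$ be Linnell's division ring.

\begin{theorem}[Jaikin-Zapirain {\cite[Corollary 1.2]{JZ}}]\label{t: Jaikin}
Let $C$ be a finitely generated subgroup of a free group $A$, not contained in any subgroup of smaller rank. Then the natural map $\mathcal{D}(A)\otimes_{\Q C}I_C\to\mathcal{D}(A)\otimes_{\Q A}I_A$ is injective.
\end{theorem}

\begin{lemma}\label{l: L2}
Let $\Gamma$ be a hyperbolic group with a simple splitting whose edge group $H$ has rank $M$. If every subgroup of rank at most $2M+1$ is free, then $b^{(2)}_2(\Gamma)=0$ and $\Gamma$ is locally quasiconvex.
\end{lemma}
\begin{proof}
Let $A_i$ be the one or two vertex groups. Choose $C_i\subseteq A_i$ of least rank among the subgroups that contain the images of $H$ in $A_i$. Replacing each $A_i$ by $C_i$ gives a graph of groups whose fundamental group $B$ embeds in $\Gamma$. The rank of $B$ is at most $2M+1$, so $B$ is free. Furthermore, $\Gamma$ is obtained from $B$ by amalgamating each $A_i$ along $C_i$.

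Let $P\subseteq\Gamma$ be finitely generated, and set $V=\U(P)\otimes_{\Q P}\Q\Gamma$. This is a submodule of $\U(\Gamma)$: after clearing denominators, the summands for distinct cosets of $P$ have disjoint supports in $\ell^2(\Gamma)$. Since $\mathcal{D}(A_i)$ is a division ring, the map in Theorem \ref{t: Jaikin} stays injective with coefficients in $\U(\Gamma)$. Since $I_{C_i}$ is a free module, it then stays injective with coefficients in $V$. Hence $H_1(C_i;V)\to H_1(A_i;V)$ is injective. The Mayer--Vietoris sequence
\[
0\to H_2(\Gamma;V)\to\bigoplus_iH_1(C_i;V)\to H_1(B;V)\oplus\bigoplus_iH_1(A_i;V)\to H_1(\Gamma;V)
\]
now shows that $H_2(\Gamma;V)=0$ and that $H_1(B;V)$ injects into $H_1(\Gamma;V)$. Taking $P=\Gamma$, we get $b^{(2)}_2(\Gamma)=0$.

In general, Shapiro's lemma identifies $H_1(\Gamma;V)$ with $H_1(P;\U(P))$, and identifies $H_1(P\cap B;\U(P))$ with a summand of $H_1(B;V)$. Therefore
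\[
b^{(2)}_1(P\cap B)\leq b^{(2)}_1(P)<\infty~,
\]
and so the free group $P\cap B$ is finitely generated. By Howson's theorem in $B$, so is $P\cap H$.

The same holds for every conjugate of $P$. Thus the splitting of $P$ induced by the simple splitting has finitely generated edge groups, and hence finitely generated vertex groups. These are quasiconvex in the free vertex groups of $\Gamma$. As $H$ is malnormal and quasiconvex, this implies that $P$ is quasiconvex, by the criterion of Bigdely--Wise \cite[Theorem C]{BW}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t: Free-by-cyclic}]
Apply Lemma \ref{l: Simple}, then Lemma \ref{l: r-free} with $r=2M+1$, and then Remark \ref{r: Minimal}. We obtain a non-free quasiconvex subgroup that satisfies the hypotheses of Lemma \ref{l: L2}. It is locally quasiconvex, has cohomological dimension two and has $b^{(2)}_2=0$.

Kielak and Linton proved that a virtually compact special hyperbolic group with rational cohomological dimension at most two and $b^{(2)}_2=0$ is virtually free-by-cyclic \cite[Theorem 1.1]{KL}. Our subgroup is torsion-free, so its free-by-cyclic subgroup of finite index is not free. A one-ended free factor of the latter is the group required.
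\end{proof}

\section{Half-spaces and collars}

From now until the end of the proof of Theorem \ref{t: Menger}, $G$ is as in that theorem, and $\phi:G\to\Z$ is a surjection with free kernel $N$.

\begin{lemma}
After replacing $G$ by $\phi^{-1}(c\Z)$ for some $c\geq1$, and $\phi$ by $\phi/c$, we may assume the following. The group $G$ is an HNN extension with finitely generated vertex group $A\subseteq N$, finitely generated edge group $H$ and stable letter $t$, where $\phi(t)=1$ and $H$ is malnormal in $G$.
\end{lemma}
\begin{proof}
Apart from malnormality, such a splitting exists by \cite{BS}. Here $H$ and $t^{-1}Ht$ are subgroups of $A$. Choose the splitting so that $H$ has least rank and, subject to this, is maximal under inclusion. This is possible because ascending chains of subgroups of bounded rank in a free group terminate \cite{Takahasi}.

Suppose that $H\cap aHa^{-1}\neq1$ for some $a\in A\sm H$. Then $H'=\gen{H,a}$ is a proper quotient of $H*\Z$, so its rank is at most that of $H$. But $G$ is also an HNN extension over $H'$, with vertex group $A*_{t^{-1}Ht}t^{-1}H't$. This contradicts the choice of $H$. So $H$ is malnormal in $A$, and by symmetry so is $t^{-1}Ht$.

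Define the \emph{height} of the edge $gH$ of the Bass--Serre tree to be $\phi(g)$. We have shown that two adjacent edges of equal height have trivial common stabiliser. Any path between distinct edges of equal height contains such a pair, so $H$ is malnormal in $N$. Choose $c$ larger than $|\phi(g)|$ for the finitely many double cosets $HgH$ with $H\cap gHg^{-1}\neq 1$. Then $H$ is malnormal in $\phi^{-1}(c\Z)$. Collapsing the edges whose height is not divisible by $c$ gives the required splitting.
\end{proof}

Let $T$ be the Bass--Serre tree, let $v_0$ be the vertex fixed by $A$, and let $e_0$ be the edge from $v_0$ to $tv_0$, with stabiliser $H$. We use the Cayley graph of $G$ for a generating set that consists of $t$ and generators of $A$. Write $\dist$ for its metric, and note that $\phi$ is 1-Lipschitz. Fix a visual metric $d$ on $\partial G$, so that $d(\xi,\zeta)$ is comparable to $\exp(-\kappa\dist(1,(\xi,\zeta)))$ for some $\kappa>0$. Here $(\xi,\zeta)$ is a geodesic with endpoints $\xi$ and $\zeta$.

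The \emph{wall} of the edge $ge_0$ is the coset $gH$. For an oriented edge $e$, with stabiliser $G_e$ and reverse $\bar e$, let $X_e$ be the set of $g\in G$ such that $e$ points towards $gv_0$. Every path from $X_e$ to $X_{\bar e}$ meets the wall of $e$. So the sets $X_e$ are uniformly quasiconvex, and $\Lambda X_e\cap\Lambda X_{\bar e}=\Lambda G_e$. The open set
\[
U_e=\partial G\sm\Lambda X_{\bar e}=\Lambda X_e\sm\Lambda G_e
\]
is the \emph{half-space} of $e$. It is non-empty, as it contains a fixed point of a conjugate of $t$.

\begin{lemma}\label{l: Half-spaces}
\begin{enumerate}
\item Let $S\subseteq T$ be a subtree. Let $K$ be a subgroup that acts cocompactly on $S$ and contains a subgroup of finite index in the stabiliser of each vertex of $S$. Then $\partial G$ is the disjoint union of $\Lambda K$ and the half-spaces $U_e$ of the edges $e$ that leave $S$.
\item Every continuum in $\partial G$ with more than one point meets half-spaces $U_e$ for which $e$ points away from $v_0$ and $\diam\Lambda X_e$ is arbitrarily small.
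\end{enumerate}
\end{lemma}
\begin{proof}
The set $\{g\mid gv_0\in S\}$ is at finite Hausdorff distance from $K$, and its complement is the disjoint union of the $X_e$ for $e$ leaving $S$. A geodesic ray either returns to this set infinitely often or eventually stays in one $X_e$. Since $\Lambda G_e\subseteq\Lambda K\subseteq\Lambda X_{\bar e}$, the first assertion follows.

The vertex stabilisers are quasiconvex and free, so their limit sets are compact and zero-dimensional. The union of these countably many sets is also zero-dimensional. So the continuum has a point $\xi$ outside all of them. Applying the first assertion to one vertex at a time, we find a ray $e_1,e_2,\ldots$ from $v_0$ with $\xi\in U_{e_n}$ for all $n$. Since $\dist(1,X_{e_n})\geq n$, the diameters tend to zero.
\end{proof}

A \emph{region} is a component of a half-space. The group $H$ acts freely, properly discontinuously and cocompactly on the locally connected space $\partial G\sm\Lambda H=U_{e_0}\sqcup U_{\bar e_0}$. Hence the regions in this space fall into finitely many $H$-orbits. Let $\Delta_1,\ldots,\Delta_q$ be representatives.

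The stabiliser $H_j\subseteq H$ of $\Delta_j$ acts cocompactly on $\Delta_j$. So $H_j$ is a finitely generated free group, and $\Lambda H_j$ is the frontier of $\Delta_j$. This frontier separates $\partial G$, and no finite set separates the Menger curve, so $H_j$ is non-abelian.

Let $w_j$ be the product of the squares of a basis of $H_j$. Then $H_j$ is the fundamental group of a compact surface with boundary $w_j$. Write $w_j^\pm$ for the pair of fixed points of $w_j$, and fix a geodesic $\ell_j$ that joins them. The next lemma is the only place where we use the non-planarity of $\partial G$.

\begin{lemma}\label{l: Collars}
For each $j$, there are a $\gen{w_j}$-invariant arc $\alpha_j$ with endpoints $w_j^\pm$, and $\gen{w_j}$-invariant open sets $O'_j\subseteq O_j\subseteq\Delta_j$ that contain $\alpha_j\sm w_j^\pm$, such that:
\begin{enumerate}
\item the closure of $O'_j$ lies in $O_j\cup w_j^\pm$;
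\item $hO_j\cap O_j=\varnothing$ for every $h\in H\sm\gen{w_j}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The quotient $\Delta_j/H_j$ is a continuum that is locally homeomorphic to the Menger curve. By Anderson's characterisation \cite{Anderson}, it is the Menger curve. Therefore every loop in it can be approximated by embedded loops \cite{BestvinaM}. Choose a loop with monodromy $w_j$ in the covering $\Delta_j\to\Delta_j/H_j$. A close enough embedded approximation has the same monodromy. So its preimage has a component that is a line with stabiliser $\gen{w_j}$. Let $\alpha_j$ be the closure of this line.

The local homeomorphism $\Delta_j/\gen{w_j}\to\Delta_j/H_j$ is injective on the circle covered by the line, and hence on an open neighbourhood of that circle. Let $O_j$ be the preimage of this neighbourhood. Let $O'_j$ be the preimage of a smaller neighbourhood with compact closure in it.
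\end{proof}

\begin{definition}
A \emph{collar of type $j$} is a coset $c=g\gen{w_j}$. Its \emph{height} is $\phi(g)$, its \emph{endpoints} are $gw_j^\pm$ and its \emph{axis} is $g\ell_j$. We write $O(c)=gO_j$ and $O'(c)=gO'_j$.
\end{definition}

The axis is only well defined up to a uniformly bounded Hausdorff distance, which will not matter.

\begin{lemma}\label{l: Far axes}
There is $R_0$ with the following property. Let $c$ and $c'$ be collars whose axes are at least $R_0$ apart. Then they have no endpoint in common. If, moreover, the endpoints of $c$ lie in $O'(c')$ and the endpoints of $c'$ lie in $O'(c)$, then $O(c)\cup O(c')=\partial G$.
\end{lemma}
\begin{proof}
The first assertion is clear. Every point of $O'_j$ can be moved by $\gen{w_j}$ into a fixed compact subset of $O_j$. So there is $D$ such that every geodesic from $O'_j$ to $\partial G\sm O_j$ comes within $D$ of $\ell_j$.

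Suppose that $\xi$ lies in neither $O(c)$ nor $O(c')$. Then the geodesic from an endpoint of $c'$ to $\xi$ comes within $D$ of the axis of $c$, and the same holds with $c$ and $c'$ exchanged. In a tree, one of these two geodesics would stay at least $R_0/2$ from the axis in question. By tree approximation, this is a contradiction for large $R_0$.
\end{proof}

\section{Fences}

We now choose walls whose deletion confines continua through $w_j^\pm$ to $O'_j$. We then show that sparse translates of these walls do not separate the two points of $w_j^\pm$. Tree approximation gives the following estimate for distinct $\xi,\zeta\notin w_j^\pm$, up to multiplicative constants:
\begin{equation}\label{e: Ratio}
\min\left\{1,\frac{d(\xi,\zeta)}{d(\xi,w_j^\pm)}\right\}\asymp\exp\big(-\kappa\dist(\ell_j,(\xi,\zeta))\big)~.
\end{equation}

\begin{lemma}\label{l: Fence}
For each $j$, there is a $\gen{w_j}$-invariant set $\Phi_j$ of oriented edges of $T$, with finitely many orbits. There is also a finitely generated subgroup $Q_j\subseteq N$, which contains $w_j$ and a subgroup of finite index in $G_e$ for each $e\in\Phi_j$. These have the following properties.
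\begin{enumerate}
\item A continuum that contains $w_j^\pm$, and misses $U_e$ for every $e\in\Phi_j$, lies in $O'_j\cup w_j^\pm$.
\item If $g\in Q_j\sm\gen{w_j}$ then $\dist(\ell_j,g\ell_j)\geq R_0$.
\item Every edge $e\in Q_j\Phi_j$ points away from $v_0$. There is $\theta>0$ such that $d(\xi,\zeta)>\theta\,d(\xi,w_j^\pm)$ whenever $\xi\in\alpha_j$, $e\in Q_j\Phi_j$ and $\zeta\in U_e$.
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the subscript $j$. Choose a compact set $E$ with $\gen{w}E=\partial G\sm(O'\cup w^\pm)$, and $\eta>0$ with $d(E,\alpha)>3\eta$. Let $E'$ be the closed $\eta$-neighbourhood of $E$. Choose $0<\epsilon<\eta$ so small that a geodesic is at least $R_0$ from $\ell$ whenever both its endpoints are within $2\epsilon$ of a single point of $E'$.

The continua in $E'$ of diameter at least $\eta$ form a compact set in the Hausdorff metric. By Lemma \ref{l: Half-spaces}, each of them meets some $U_e$ with $e$ pointing away from $v_0$ and $\diam\Lambda X_e<\epsilon$. Meeting $U_e$ is an open condition, so finitely many such edges suffice. Take all their $\gen{w}$-translates, and discard any edge that is separated from $v_0$ by another of them. Let $\Phi$ be what remains. Since $w$ fixes $v_0$, the set $\Phi$ is invariant, and discarding does not change the union of the half-spaces.

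If a continuum contains $w^\pm$ and a point of $E$, then it has a subcontinuum in $E'$ of diameter at least $\eta$. This proves the first property.

The compact sets $\Lambda X_e$, for $e\in\Phi$, miss $\alpha$. They are pairwise disjoint, because they are not nested and $H$ is malnormal. Thicken them equivariantly to pairwise disjoint compact neighbourhoods $V_e$ that miss $\alpha$. By the choice of $\epsilon$, we may arrange that any geodesic with both endpoints in one $V_e$ is at least $R_0$ from $\ell$. Let $V=\bigcup_{e\in\Phi}V_e$.

The set $(V\cup w^\pm)\sm V_e$ is compact and misses $\Lambda G_e$, while $V_e$ is a neighbourhood of $\Lambda G_e$. So all but finitely many elements of $G_e$ map this set into $V_e$. By residual finiteness, we can choose subgroups $J_e\subseteq G_e$ of finite index, equivariantly under $\gen{w}$, such that every non-trivial element of $J_e$ does so. Let $Q$ be generated by $w$ and the $J_e$.

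Any $g\in Q\sm\gen{w}$ has the form $h_1\cdots h_sw^i$, where $s\geq1$, each $h_k$ is a non-trivial element of $J_{e_k}$, and $e_k\neq e_{k+1}$. Ping-pong gives $gw^\pm\subseteq V_{e_1}$, which proves the second property. Since $J_e$ preserves $\Lambda X_e$, ping-pong also gives $\Lambda X_e\subseteq V$ for every $e\in Q\Phi$. In particular $\Lambda X_e$ misses $w^\pm\subseteq\Lambda A$, so $e$ points away from $v_0$. Finally, $V$ and $\alpha\sm w^\pm$ have disjoint compact images in $(\partial G\sm w^\pm)/\gen{w}$. So geodesics between them come uniformly close to $\ell$, and the third property follows from (\ref{e: Ratio}).
\end{proof}

Since $\partial G$ is connected and has no local cut points, it is \emph{annularly linearly connected} \cite[proof of Corollary 1.2]{Mackay}. That is, there is $L\geq1$ such that any two points of $\overline B(x,2r)\sm B(x,r)$ are joined by a path in $\overline B(x,2Lr)\sm B(x,r/L)$, for all $x$ and $r$.

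\begin{lemma}\label{l: Avoidance}
For each $\theta>0$ there is $\lambda>0$ with the following property. Let $\alpha$ be a path in $\partial G$ with set of endpoints $\partial\alpha$. Let $B(x_i,r_i)$ be a countable family of open balls such that:
\begin{enumerate}
\item[(a)] $r_i\leq\lambda\,d(x_i,\partial\alpha)$;
\item[(b)] if $i\neq k$ and $r_k\leq r_i$, then $r_k\leq\lambda r_i$ or $d(x_i,x_k)\geq r_i/\lambda$.
\end{enumerate}
Then there is a continuum that contains $\partial\alpha$ and misses all the balls, each point $\zeta$ of which satisfies $d(\xi,\zeta)\leq\theta\,d(\xi,\partial\alpha)$ for some $\xi\in\alpha$.
\end{lemma}
\begin{proof}
Set $b=4L^2$, and choose $\lambda<1/(6b)$ so that $4b\leq\theta(1/\lambda-b)$. The conclusion passes to Hausdorff limits, so we may assume that the family is finite, with $r_1\geq\ldots\geq r_n$. Write $B^+_i=\overline B(x_i,br_i)$. By (a), these balls miss $\partial\alpha$.

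Starting from $\beta_0=\alpha$, we define paths $\beta_i$ inductively. If $\beta_{i-1}$ misses $B(x_i,2r_i)$, let $\beta_i=\beta_{i-1}$. Otherwise, take the first and last points of $\beta_{i-1}$ at distance $2Lr_i$ from $x_i$, and replace the subpath between them by a path in $B_i^+\sm B(x_i,2r_i)$. In both cases $\beta_i$ misses $B(x_i,2r_i)$.

Let $\zeta\in\beta_n\sm\beta_i$. Tracing back through the replacements, we find indices $i<k_1<\ldots<k_s$ such that $B^+_{k_1}$ contains a point $\xi\in\beta_i$, consecutive balls $B^+_{k_u}$ and $B^+_{k_{u+1}}$ meet, and $\zeta\in B^+_{k_s}$. By (b), $r_{k_{u+1}}\leq\lambda r_{k_u}$. Writing $k=k_1$, we obtain $d(\xi,\zeta)\leq4br_k$.

Suppose that $\zeta\in\beta_n$ lies in $B(x_i,r_i)$. Then $\zeta\notin\beta_i$, so the last paragraph applies. It gives $d(x_i,x_k)\leq6br_i$, so $r_k\leq\lambda r_i$ by (b). Hence $d(\xi,x_i)<2r_i$, which is impossible for $\xi\in\beta_i$. Thus $\beta_n$ misses all the balls.

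Finally, apply the same paragraph with $i=0$. Since $d(\xi,\partial\alpha)\geq(1/\lambda-b)r_k$ by (a), we get $d(\xi,\zeta)\leq\theta\,d(\xi,\partial\alpha)$.
\end{proof}

\begin{definition}
The \emph{fence} of a collar $g\gen{w_j}$ is the set of edges $g\Phi_j$, and its \emph{cluster} is the coset $gQ_j$. The \emph{edges} of this cluster are the elements of $gQ_j\Phi_j$.
\end{definition}

The clusters are uniformly quasiconvex. The axis of a collar, and the walls of all the edges of its cluster, lie in a uniform neighbourhood of that cluster.

\begin{proposition}\label{p: Survival}
There is $R$ with the following property. Let $\mathcal{C}$ be a family of clusters that are pairwise at least $R$ apart, and let $c=g\gen{w_j}$ be a collar whose cluster is in $\mathcal{C}$. Then there is a continuum that contains the endpoints of $c$ and misses $U_e$ whenever $e$ is an edge of a cluster in $\mathcal{C}$, oriented away from $gv_0$.
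\end{proposition}
\begin{proof}
We may translate so that $g=1$. Let $Y_i$ be the clusters in $\mathcal{C}$ other than $Q_j$, and let $p_i$ be a point of $Y_i$ nearest to $1$. If $e$ is an edge of $Y_i$ oriented away from $v_0$, then a ray from $1$ to a point of $U_e$ meets the wall of $e$. By quasiconvexity, this ray passes uniformly close to $p_i$. So all these half-spaces lie in a single ball $B(x_i,r_i)$. Here the ray to $x_i$ passes uniformly close to $p_i$, and $r_i=C\exp(-\kappa|p_i|)$ for a constant $C$ independent of $R$.

Take $\theta$ from Lemma \ref{l: Fence} and $\lambda$ from Lemma \ref{l: Avoidance}. We check the hypotheses of the latter for large $R$, with all distances understood up to uniform additive errors. The point $p_i$ is at least $R$ from $\ell_j$. So the ray to $x_i$ leaves $\ell_j$ at least $R$ before it reaches $p_i$, which gives (a). If $i\neq k$ and $|p_k|\geq|p_i|$, then $\dist(p_i,p_k)\geq R$. So either $|p_k|\geq|p_i|+R/2$, or the rays to $x_i$ and $x_k$ diverge at least $R/4$ before $p_i$. This gives (b).

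Apply Lemma \ref{l: Avoidance} to $\alpha_j$. The resulting continuum misses the half-spaces of the $Y_i$. It misses those of $Q_j$ by the third property in Lemma \ref{l: Fence}.
\end{proof}

\section{The graph of free groups}

Fix $R$ as in Proposition \ref{p: Survival}. Enlarge it so that collars whose clusters are $R$ apart have axes at least $R_0$ apart. Each $Q_j$ is separable, so it lies in a subgroup of finite index whose elements of length less than $R$ all belong to $Q_j$. Let $G_0$ be a normal subgroup of finite index in $G$ that is contained in all these subgroups. Then
\begin{equation}\label{e: Sparse}
\dist(Q_j,gQ_j)\geq R\quad\text{for all }g\in G_0\sm Q_j~.
\end{equation}

Let $n_j$ be the number of orbits of $N\cap G_0$ on $N/\gen{w_j}$, which is finite, and let $n=\sum_jn_j$. Choose a list of types $j(1),\ldots,j(n)$ in which each $j$ occurs $n_j$ times. Choose $s\in G_0$ such that $\phi(s)$ is larger than $R$, and larger than the length of every path in $T$ that starts at $v_0$ and ends with an edge of some $\Phi_j$ without backtracking. Set
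\[
m=(n+1)\phi(s)~,\qquad G_1=G_0\cap\phi^{-1}(m\Z)~.
\]

\begin{definition}
A collar is \emph{outer} if its height is divisible by $m$. It is \emph{inner} if it is a $G_1$-translate of $s^i\gen{w_{j(i)}}$ for some $1\leq i\leq n$.
\end{definition}

Since $\phi(G_1)=m\Z$, there are exactly $n_j$ $G_1$-orbits of outer collars of type $j$. By construction, there are also exactly $n_j$ orbits of inner collars of type $j$. The stabiliser in $G_1$ of a collar $c=g\gen{w_j}$ is the infinite cyclic group
\[
G_c=G_0\cap g\gen{w_j}g^{-1}~.
\]

Distinct clusters of inner collars are at least $R$ apart. This follows from (\ref{e: Sparse}) if their heights are equal, and from $\phi(s)>R$ otherwise. Together with the second property in Lemma \ref{l: Fence}, it shows that the axes of distinct inner collars are at least $R_0$ apart.

Call an edge of $T$ a \emph{level edge} if its height is divisible by $m$, and a \emph{fence edge} if it belongs, with either orientation, to the fence of an inner collar. By the choice of $s$, no edge is of both kinds. A \emph{chamber} is a component $S$ of the complement in $T$ of the level edges and the fence edges.

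The stabiliser $K_S$ of $S$ in $G_1$ acts cocompactly on $S$, so it is finitely generated. The edges of $S$ have bounded height, so $K_S\subseteq N$. Thus $K_S$ is a quasiconvex free group. By Lemma \ref{l: Half-spaces},
\[
Z_S\ :=\ \Lambda K_S\ \cup\bigcup_{\substack{e\text{ leaves }S\\ e\text{ level}}}U_e\ =\ \partial G\ \sm\bigcup_{\substack{e\text{ leaves }S\\ e\text{ fence}}}U_e~.
\]
The \emph{regions of $S$} are the components of the half-spaces in the first union. They form finitely many $K_S$-orbits. By Lemma \ref{l: Null}, only finitely many of them have diameter greater than any given positive number.

An outer collar $c=g\gen{w_j}$ has $O(c)\subseteq g\Delta_j\subseteq U_e$, where $e$ is one orientation of the level edge $ge_0$. We \emph{attach} $c$ to the chamber that $e$ leaves. We attach an inner collar $g\gen{w_j}$ to the chamber that contains $gv_0$. In both cases, if $c$ is attached to $S$ then $G_c\subseteq K_S$.

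Consider the Grushko decomposition of $K_S$ relative to the stabilisers of the outer collars attached to $S$. This is an action of $K_S$ on a tree with trivial edge stabilisers, in which those groups $G_c$ are elliptic. Each non-trivial vertex stabiliser contains some of them, and does not split freely relative to the ones it contains. We call these vertex stabilisers the \emph{factors} of $S$. A collar $c$ attached to $S$ \emph{belongs} to a factor $P$ if $G_c\subseteq P$.

The stabiliser of a region of $S$ has finite index in a conjugate of some $H_j$. So it is the fundamental group of a compact surface, whose boundary subgroups are the stabilisers of the outer collars in that region. It therefore lies in a single factor. In particular, every factor is non-abelian.

\begin{lemma}\label{l: Belong}
Every inner collar belongs to a factor.
\end{lemma}
\begin{proof}
Let $c$ be attached to $S$. Apply Proposition \ref{p: Survival} to the clusters of all the inner collars. It gives a continuum in $Z_S$ that contains both endpoints of $c$.

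Suppose that $G_c$ is not elliptic in the Grushko tree. An edge on its axis partitions $\Lambda K_S$ into two closed sets that separate the endpoints of $c$. The limit set of each factor, and hence the frontier of each region of $S$, lies in one of the two sets. Add each region to the set that contains its frontier. Since the diameters of the regions tend to zero, we obtain a partition of $Z_S$ into two closed sets. This contradicts the existence of the continuum.
\end{proof}

For a factor $P$ of $S$, let $Z_P\subseteq Z_S$ be the union of $\Lambda P$ and the regions of $S$ whose stabilisers lie in $P$.

\begin{lemma}\label{l: Confined}
The set $Z_P$ is a continuum. If an inner collar $c$ belongs to $P$, then $Z_P$ lies in the union of $O'(c)$ and the endpoints of $c$.
\end{lemma}
\begin{proof}
The set $Z_P$ is closed, because its regions have frontiers in $\Lambda P$ and diameters tending to zero. Suppose that it is partitioned into two non-empty closed sets. The closure of each region is connected and meets $\Lambda P$. So we get a non-trivial partition of $\Lambda P=\partial P$ into closed sets, which does not separate the endpoints of any outer collar that belongs to $P$. By \cite[Theorem 4.1]{CM}, it follows that $P$ splits freely relative to the stabilisers of these collars. This contradicts the definition of a factor.

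Now let $c=g\gen{w_j}$ be inner, and let $e\in g\Phi_j$. By the choice of $s$, the path from $gv_0$ to $e$ contains no level edge. So it leaves $S$ by a fence edge $e'$, and $U_e\subseteq U_{e'}$ misses $Z_S$. The endpoints of $c$ lie in $\Lambda P$, so the first property in Lemma \ref{l: Fence} applies to $Z_P$.
\end{proof}

Set $D(c)=O(c)$ if $c$ is outer, and $D(c)=\partial G\sm O(c)$ if $c$ is inner. These sets are non-empty.

\begin{lemma}\label{l: Disjoint}
If $c$ and $c'$ are distinct collars that belong to the same factor $P$ of a chamber $S$, then $D(c)\cap D(c')=\varnothing$.
\end{lemma}
\begin{proof}
Suppose that both are outer. Then $O(c)$ and $O(c')$ either lie in distinct regions of $S$, or are disjoint by Lemma \ref{l: Collars}.

Suppose that $c$ is inner and $c'$ is outer. Then $O(c')\subseteq Z_P\sm\Lambda P\subseteq O(c)$, by Lemma \ref{l: Confined}.

Suppose that both are inner. Their axes are at least $R_0$ apart, so they have no common endpoint. By Lemma \ref{l: Confined}, the endpoints of $c$ lie in $O'(c')$ and those of $c'$ lie in $O'(c)$. Lemma \ref{l: Far axes} gives $O(c)\cup O(c')=\partial G$.
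\end{proof}

\begin{proof}[Proof of Theorem \ref{t: Menger}]
Choose a representative of each $G_1$-orbit of pairs $(S,P)$, where $P$ is a factor of the chamber $S$. These finitely many groups $P$ will be the vertex groups. The stabiliser of $(S,P)$ in $G_1$ is $P$, and each inner or outer collar belongs to exactly one factor of its chamber, by Lemma \ref{l: Belong}. So each $G_1$-orbit of these collars corresponds to exactly one pair consisting of a vertex group $P$ and a $P$-orbit of collars that belong to $P$.

For each $j$, pair off the $n_j$ orbits of outer collars of type $j$ with the $n_j$ orbits of inner collars of type $j$. Represent such a pair by an outer collar $c$ and an inner collar $c'$, which belong to vertex groups $P$ and $P'$ respectively. As the types agree, there is $g\in G$ with $gc'=c$. As $G_0$ is normal, we have
\[
gG_{c'}g^{-1}=G_c\qquad\text{and}\qquad gD(c')=\partial G\sm D(c)~.
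\]
Join $P$ to $P'$ by an edge that identifies $G_c$ with $G_{c'}$ using $g$. Let $\Pi$ be the fundamental group of a component of the resulting finite graph of groups. It is one-ended, by the first part of Theorem \ref{t: Wilton}. The inclusions of the vertex groups and the elements $g$ define a homomorphism $\rho:\Pi\to G$. It remains to show that $\rho$ is injective.

In the Bass--Serre tree of $\Pi$, the oriented edges that leave a vertex over $P$ correspond to the collars that belong to $P$. Translating the sets $D(c)$, we assign a non-empty set $D(\varepsilon)\subseteq\partial G$ to each oriented edge $\varepsilon$, equivariantly with respect to $\rho$. The two orientations of an edge receive complementary sets. By Lemma \ref{l: Disjoint}, distinct edges that leave the same vertex receive disjoint sets.

Every vertex has infinite valence, so the sets $D(\varepsilon)$ strictly decrease along any path without backtracking. Consequently, for two distinct oriented edges, either one set strictly contains the other, or the sets are disjoint, or their complements are disjoint. In each case the sets are different. An element of $\ker\rho$ therefore fixes every edge. Since $\rho$ is injective on vertex groups, this element is trivial.
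\end{proof}

\begin{proof}[Proof of Theorem \ref{t: Main}]
Let $G\subseteq\Gamma$ be the subgroup given by Theorem \ref{t: Free-by-cyclic}. It is quasiconvex and locally quasiconvex, so any surface subgroup of $G$ is quasiconvex in $\Gamma$. Every one-ended quasiconvex subgroup of $G$ is again cubulated, locally quasiconvex and free-by-cyclic. So, by the third part of Theorem \ref{t: Wilton}, we may assume that $G$ does not split over a cyclic group.

The cohomological dimension of $G$ is two, so $\partial G$ is one-dimensional \cite{BM}. Kapovich and Kleiner proved that $\partial G$ is then a circle, a Sierpi\'nski carpet or the Menger curve \cite{KK}. In the first case $G$ is virtually a surface group. In the second, they proved that the stabiliser of a peripheral circle is virtually a surface group.

In the third case, Theorem \ref{t: Menger} provides a one-ended subgroup $\Pi$ that is a finite graph of non-abelian free groups with cyclic edge groups. It is finitely generated, hence quasiconvex in $G$, and hence hyperbolic. By the second part of Theorem \ref{t: Wilton}, $\Pi$ has a surface subgroup.
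\end{proof}

\end{document}
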